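\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\XX}{\mathsf X}
\newcommand{\Loss}{\mathsf{Loss}}
\newcommand{\Rec}{\mathsf{Rec}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Tip selection and SLE in a model of dielectric breakdown}
\author{Claude}
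\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Attach a small slit to the boundary of a planar domain, at a point chosen according to the $\eta$th power of the electric field, measured one particle length from the boundary. Repeating this step gives a conformal mapping version of the dielectric breakdown model. We study it under an arbitrarily weak bias, which multiplies the field by the power $-\eps$ of the distance to the preceding attachment point.

For every $\eps>0$ and every sufficiently large, fixed $\eta$, we prove that growth collapses onto a single tip, and that the cluster converges to a Schramm--Loewner evolution $\SLE_\kappa$ as the particle size tends to zero. We find that $\kappa\sim4/(\zeta(3/2)^2\eta)$ as $\eta\to\infty$. The limit is therefore a conformally invariant fractal, whose dimension exceeds one however large $\eta$ is. The unbiased case remains open.
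\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Biased dielectric breakdown}
Let $\HH$ be the upper half-plane. For $x\in\R$, the function
\[
\psi_x(w)=x+\sqrt{(w-x)^2-1}
\]
maps $\HH$ conformally onto $\HH\setminus(x,x+i]$. Composing such maps attaches slits to one another, as in the work of Hastings and Levitov \cite{HL}. We grow the slits in a domain $F(\HH)$, where $F$ is a conformal map with $C_F:=\sup|\log|F'||<\infty$. The identity is the basic example. We write $\br u=\max\{1,|u|\}$.

\begin{definition}[Biased dielectric breakdown]\label{def}
Fix a particle size $h>0$ and exponents $\eta,\eps>0$ with $\eps\eta>1$. Start from $\Phi_0(w)=w$ and $x_0=0$, and repeat two steps.
\begin{enumerate}
\item[] \textbf{Selection.} Let $f_n(w)=h^{-1}F(h\Phi_n(w))$. Sample $x_{n+1}\in\R$ with density proportional to
\begin{equation}\label{rule}
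\big(|f_n'(x+i)|\,\br{x-x_n}^{\eps}\big)^{-\eta}.
\end{equation}
\item[] \textbf{Attachment.} Set $\Phi_{n+1}=\Phi_n\circ\psi_{x_{n+1}}$.
\end{enumerate}
With $\mathcal H_n=\HH\setminus\Phi_n(\HH)$, the cluster is $\mathcal C_n=F(h\mathcal H_n)$. The tip of the $n$th particle is $z_n=F(h\Phi_n(x_n))$.
\end{definition}

Lebesgue measure in the variable $x$ is harmonic measure from infinity, and $1/|f_n'|$ is the electric field. Without the factor $\br{x-x_n}^\eps$, the rule \eqref{rule} is the half-plane form of the aggregate Loewner evolution $\mathrm{ALE}(0,\eta)$ of Sola, Turner, and Viklund \cite{STV}, regularized at the scale of one particle. That process is an off-lattice version of the dielectric breakdown model \cite{NPW}.

\begin{remark}
At distance $u\gg1$ from a straight tip, the field is already smaller by a factor of about $u$. The bias only changes this factor to $u^{1+\eps}$, and it does not affect attachment to the newest particle. Its role is to decide contests between tips of nearly equal strength.
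\end{remark}

Three features of the model shape its analysis.
\begin{itemize}
\item \textit{Branching.} Every boundary point remains available forever, and an old tip can outweigh the newest one.
\item \textit{Long memory.} The law of $x_{n+1}$ depends on all earlier particles, with an influence that decays polynomially.
\item \textit{Fixed noise.} The exponents stay fixed as $h\to0$. A side branch or a curl may be unlikely at a given step, but it cannot be excluded by a union bound over all $h^{-2}$ steps.
\end{itemize}

Our first result says that growth nevertheless concentrates near one point. For comparison, the boundary of the cluster occupies a length of order at least $\sqrt n$ in the variable $x$.

\begin{theorem}\label{thm:collapse}
For every $\eps>0$ there is $\eta_0(\eps)$ such that, if $\eta\ge\eta_0$, then
\[
\PP\big(|x_{n+1}-x_n|>n^{1/1000}\big)\le n^{-10}
\]
for every $h>0$ and every $n\ge n_0(\eps,\eta,C_F)$.
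\end{theorem}

The main result identifies the scaling limit. Recall that chordal $\SLE_\kappa$ is the random curve $\gamma$ generated by the Loewner equation $\partial_tg_t=2/(g_t-\sqrt\kappa B_t)$, where $B$ is a standard Brownian motion.

\begin{theorem}\label{thm:sle}
Let $\eps>0$ and $\eta\ge\eta_0(\eps)$. There is $\kappa=\kappa(\eta,\eps)\in(0,4)$, which does not depend on $F$, such that, with $n(t)=\lceil4t/h^2\rceil$,
\[
\big(hx_{n(t)},\ z_{n(t)},\ \overline{\mathcal C}_{n(t)}\big)_{0<t\le1}\ \longrightarrow\ \big(\sqrt\kappa B_t,\ F(\gamma(t)),\ F(\gamma[0,t])\big)_{0<t\le1}
\]
in distribution as $h\to0$. The convergence is uniform in $t$, with the Hausdorff metric in the third coordinate.
\end{theorem}

In words, the cluster becomes a simple random curve whose law is conformally invariant, although the rule \eqref{rule} depends on $F$. The curve $\SLE_\kappa$ has Hausdorff dimension $1+\kappa/8$ when $\kappa\le8$ \cite{Bef}. We determine this dimension to first order.

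\begin{theorem}\label{thm:kappa}
For every $\eps>0$, we have $\eta\,\kappa(\eta,\eps)\to4/\zeta(3/2)^2$ as $\eta\to\infty$, where $\zeta$ is the Riemann zeta function. Hence the limiting cluster has dimension
\[
1+\frac{1+o(1)}{2\,\zeta(3/2)^2\,\eta}.
\]
\end{theorem}

\subsection{Scaling limits of dynamics driven by harmonic measure}
Our starting point is the work of Calvert, Ganguly, and Hammond \cite{CGH} on harmonic activation and transport, in which harmonic measure rearranges a fixed number of particles. They show that spread-out configurations collapse, that collapse creates renewals, and that renewals make the center of mass diffusive. We carry out a program of the same kind, in conformal coordinates, for a growth process in which the number of particles diverges. We do not use their estimates.

The central question about such growth is whether it is fractal. For diffusion-limited aggregation and dielectric breakdown on $\mathbb Z^2$, there are upper bounds on the radius \cite{Kes,LS}. For the former, it is unknown whether the radius is much larger than $\sqrt n$; see \cite{DJ} for recent progress. For conformal mapping models with $\eta\ge0$, the published limits are disks \cite{NT,NST}, straight slits \cite{STV}, and finite unions of geodesically growing arcs \cite{Hig2}. The last two results use a regularization much smaller than a particle, so that side branches never form. Sola, Turner, and Viklund report simulations which suggest stochastic behavior at intermediate regularizations. The closest result to ours is that of Higgs \cite{Hig1}, who obtains $\SLE_4$ when $\eta<-2$ and the regularization is extremely small. There, each particle attaches at one of the two base points of its predecessor, so the attachment points essentially perform a simple random walk.

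The behavior at large $\eta$ is disputed in the physics literature. Hastings \cite{Has1,Has2} argued that clusters are one-dimensional beyond a finite critical exponent. Mathiesen, Jensen, and Bakke \cite{MJB} concluded from simulations that dimension one is reached only as $\eta\to\infty$. Our model shows part of each picture: it has no macroscopic branches, but the surviving branch is rough. The expectation that tip growth leads to SLE goes back to studies of the Laplacian random walk \cite{Has3,Law}, in which branching is forbidden by definition.

Our theorems do not settle this dispute for the original model. They require a bias, and the particles have fixed capacity, as in \cite{STV,Hig1}, and not fixed Euclidean size. They also say nothing about moderate $\eta$, which is the regime of diffusion-limited aggregation.

\begin{conjecture}
For large $\eta$, the unbiased process $\mathrm{ALE}(0,\eta)$, grown from a disk and regularized at the particle scale, converges to radial $\SLE_\kappa$ for some $\kappa>0$.
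\end{conjecture}

\subsection*{Organization}
Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:conf} collects deterministic estimates. Section~\ref{sec:trunc} introduces truncated processes and states three propositions which together form an induction on scales. We prove them in Sections~\ref{sec:base}--\ref{sec:jumps}, the last of which also proves Theorem~\ref{thm:collapse}. Section~\ref{sec:limit} proves Theorems~\ref{thm:sle} and~\ref{thm:kappa}. Two calculations are deferred to the appendix.

\section{Conceptual overview}\label{sec:overview}

\subsection{The source of the noise}
Write $\xi_n=x_n-x_{n-1}$. By the distortion theorem, attaching a slit at $x$ never decreases the field measured at $x+i$, and the increase is small only if the cluster is locally straight. When $\eta$ is large, the process therefore straightens quickly from any initial shape. Near a straight tip, we will see that
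\begin{equation}\label{ar}
\sum_{j\ge0}(j+1)^{-3/2}\,\xi_{n-j}\approx\omega_n,
\end{equation}
where the $\omega_n$ are independent Gaussian variables of variance $1/\eta$. This explains the constant in Theorem~\ref{thm:kappa}. However, the errors in \eqref{ar} could add up to a drift, and any drift would eventually dominate.

\subsection{Renewal}
Suppose that two clusters share their last $m$ increments. Their selection rules then differ by roughly $1/m$. This quantity is square-summable, so the two clusters can be coupled to have equal increments forever. Coupling a cluster with its mirror image shows that there is no drift. The bound $1/m$ itself relies on diffusive behavior at smaller scales, so we argue by induction.

\subsection{Competition between tips}
The renewal argument needs bounded increments. To remove this restriction, we observe that a jump of length $M$ is unlikely unless it lands where the field is stronger by a factor $M^{\eps/2}$. The field can increase only polynomially in time, and we control how much it can decrease between long jumps. There are thus only boundedly many long jumps in a polynomially long period. In particular, there is a long stretch without any, after which the active tip is too strong to be displaced.

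\section{Conformal estimates}\label{sec:conf}

Throughout, $C$ and $c$ denote positive absolute constants, unless we say otherwise. For a univalent function $f$ on $\HH$ and $w=x+iy$, let
\[
\Lambda_f(w)=\log\big(|f'(w)|/y\big).
\]
Bieberbach's inequality $|a_2|\le2$ takes the form $|yf''(w)/f'(w)-i|\le2$ in the half-plane. It gives
\begin{equation}\label{koebe}
\partial_y\Lambda_f\le0,\qquad|\partial_x\Lambda_f|\le2/y,\qquad|\nabla\Lambda_f|\le4/y.
\end{equation}
By its equality case, $\partial_y\Lambda_f(i)=0$ only if $f(w)$ is an affine function of $w^2$.

A \emph{past} is a pair $(f_0,x_0)$, where $f_0$ is any univalent function on $\HH$ and $x_0\in\R$. Given a past and real numbers $x_1,x_2,\dots$, we set
\[
f_n=f_{n-1}\circ\psi_{x_n},\quad\Lambda_n=\Lambda_{f_n},\quad L_n=\Lambda_n(x_n+i),\quad\osc(k,n)=\max_{k\le l,l'\le n}|x_l-x_{l'}|.
\]
A small value of $L_n$ means a strong field at the newest tip.

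\subsection{The backward flow}
The following identities are discrete forms of standard ones for the reverse Loewner flow (compare \cite{RS}). Fix $n$ and $w\in\HH$. Let $w_0=w$ and $w_{j+1}=\psi_{x_{n-j}}(w_j)$, so that $f_n(w)=f_{n-j}(w_j)$. Write
\[
Z_j=w_j-x_{n-j}=X_j+iY_j,\qquad y_j=Y_j^2,\qquad Q_j=X_jY_j,\qquad d_j=\operatorname{Re}w-x_{n-j}.
\]
The real and imaginary parts of $(w_{j+1}-x_{n-j})^2=Z_j^2-1$ give
\begin{equation}\label{flow}
y_{j+1}-y_j=\big(1+X_j^2/y_{j+1}\big)^{-1},\qquad Q_{j+1}=Q_j+Y_{j+1}\xi_{n-j}.
\end{equation}
Summing the second identity by parts, we find
\begin{equation}\label{parts}
Q_j=Y_jd_j-\sum_{l<j}(Y_{l+1}-Y_l)d_l,\qquad\text{so}\qquad|X_j|\le2\max_{l\le j}|d_l|.
\end{equation}
By the chain rule,
\begin{equation}\label{action}
\Lambda_n(w)=\Lambda_{n-m}(w_m)+\sum_{j<m}a_j,\qquad a_j=\frac12\log\frac{1+Q_j^2/y_j^2}{1+Q_j^2/y_{j+1}^2}.
\end{equation}
Since $0\le y_{j+1}-y_j\le1$, we have
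\begin{equation}\label{abound}
0\le a_j\le\min\big\{X_j^2/y_j^2,\ \log(y_{j+1}/y_j)\big\}.
\end{equation}

\begin{lemma}\label{lem:amb}
\begin{enumerate}
\item[(a)] Let $r>0$ and $\lambda\ge2$. If $y,y'\ge r$, and if $y$, $y'$, $\sqrt n$, $|x-x_0|$, and $\osc(0,n)$ are at most $\lambda r$, then $|\Lambda_n(x+iy)-\Lambda_0(x_0+iy')|\le C\log\lambda$.
\item[(b)] If $n\le l$, then
\[
\Lambda_n(x_n+i\sqrt l)\le\Lambda_0(x_0+i\sqrt{n+l})+C\log\big(1+\osc(0,n)/\sqrt l\big).
\]
\item[(c)] If $|\log|f_0'||\le C_F$, then, for all $x+iy\in\HH$,
\[
-\tfrac12\log(y^2+n)-C_F\le\Lambda_n(x+iy)\le\tfrac12\log(y^2+n)-2\log y+C_F.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use \eqref{action} with $m=n$. By \eqref{abound}, the sum lies between $0$ and $\log(y_n/y_0)$, and $y_0\le y_n\le y_0+n$. This gives (c). In (a), it follows from \eqref{parts} that $w_n$ is within hyperbolic distance $C\log\lambda$ of $x_0+iy'$, so \eqref{koebe} applies.

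For (b), let $o=\osc(0,n)/\sqrt l$. Part (a) covers $o\ge1$. If $o\le1$, then $|X_j|\le2o\sqrt l$, the sum in \eqref{action} is at most $4o^2$, and $y_n\ge l$ is within $4o^2l$ of $n+l$. Hence $w_n$ is within hyperbolic distance $Co$ of $x_0+i\sqrt{n+l}$.
\end{proof}

Part (c) shows that \eqref{rule} is integrable.

\subsection{Straight tips}
Define the \emph{gain} of the $n$th particle by
\[
G_n=\Lambda_{n-1}(x_n+i)-L_n=\Lambda_{n-1}(x_n+i)-\Lambda_{n-1}(x_n+i\sqrt2)\ge0.
\]

\begin{lemma}\label{lem:rigid}
For every $\delta>0$ there is $g>0$ such that $G_n\le g$ implies
\[
\big|\Lambda_n(x_n+u+i)-L_n-\tfrac12\log(1+u^2)\big|\le\delta\qquad\text{for }|u|\le2.
\]
\end{lemma}

\begin{proof}
We may assume that $x_n=0$, $f_{n-1}(i)=0$, and $f_{n-1}'(i)=1$. The univalent functions with this normalization form a compact family. If $G_n=0$, then $f_{n-1}$ is an affine function of $w^2$. The same is then true of $f_n$, because $\psi_0(w)^2=w^2-1$, and the left-hand side vanishes. The lemma follows by compactness.
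\end{proof}

We say that time $n$ is \emph{$(\theta,m)$-straight} if $1\le m\le n$ and $|x_n-x_{n-j}|\le\theta\sqrt j$ for all $j<m$. We also set
\[
b_j=(j+1)^{-3/2},\qquad r_m(w)=\frac{\im w}{Y_m}\Big|\frac{dw_m}{dw}\Big|.
\]
By the Schwarz--Pick lemma, $r_m(w)$ is nonincreasing in $m$.

\begin{lemma}\label{lem:lin}
The following holds for every sufficiently small absolute constant $\theta_*$. Suppose that $n$ is $(\theta,m)$-straight, with $\theta\le\theta_*$, and let $w=x_n+u+i$ with $|u|\le\theta$. Then $y_m\ge m/2$, $\sum_{j<m}a_j\le C\theta^2\log(m+1)$, $r_m(w)\le Cm^{-0.99}$, and
\begin{equation}\label{lin}
\Big|\partial_x\Lambda_n(w)-u-\sum_{j=1}^{m-1}b_j\xi_{n+1-j}\Big|\le C(\theta^3+m^{-0.99}).
\end{equation}
\end{lemma}

The proof is in the appendix.

\subsection{The influence of the remote past}
The quantity $r_m$ controls how much the first term of \eqref{action} varies near the tip.

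\begin{lemma}\label{lem:remote}
For every univalent $f$ and every $u\in\R$,
\[
\big|\Lambda_f(w_m(x_n+u+i))-\Lambda_f(w_m(x_n+i))\big|\le4\,r_m(x_n+i)\,|u|(1+|u|)^6.
\]
\end{lemma}

\begin{proof}
By \eqref{koebe}, the derivative in $u$ is at most $4r_m(x_n+u+i)$. Bieberbach's inequality and the Schwarz--Pick lemma show that $\log r_m$ is $3$-Lipschitz in the hyperbolic metric. The distance from $i$ to $u+i$ is at most $2\log(1+|u|)$.
\end{proof}

The next lemma, also proved in the appendix, bounds $r_m$ when the cluster is straight only at most scales. Call $l$ \emph{bad} if $\osc(n-4^{l+1},n)>\theta_*2^l$.

\begin{lemma}\label{lem:contract}
If $4^k\le n$ and $B$ of the integers $0,\dots,k-1$ are bad, then $r_{4^k}(x_n+i)\le C^{B+1}4^{-0.99k}$.
\end{lemma}

\section{Truncated processes and the induction on scales}\label{sec:trunc}

\begin{definition}
For $M\in[2,\infty)$, the $M$-process from a past $(f_0,x_0)$ samples $x_{n+1}$ with density proportional to \eqref{rule} on $[x_n-M,x_n+M]$. We call the conditional law of $\xi_{n+1}$, given the history $\FF_n$, the kernel at time $n$.
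\end{definition}

We will use three immediate properties.
\begin{itemize}
\item After a stopping time $\tau$, the process is an $M$-process from the past $(f_\tau,x_\tau)$. An estimate which is uniform in the past can therefore be restarted.
\item Reflecting the past changes the signs of all increments, in law.
\item A process with a larger truncation, or with none, can be coupled to agree with the $M$-process before its first increment of size greater than $M$.
\end{itemize}

\subsection{Parameters}
Let $\delta_0\le0.01$ be a positive absolute constant such that $2\delta_0\log C\le0.01$, where $C$ is the constant of Lemma~\ref{lem:contract}. We set
\[
\beta=\tfrac12\min\{\eps,1\},\quad R=\lceil2/\delta_0\rceil,\quad A=\max\{1300,4R\},\quad H=R\lceil20/\beta\rceil,\quad K=12AH/\beta,
\]
and $\alpha=0.0008$. We then choose, in this order, a large moment $q\ge8$, large constants $C_1\le C_2$, and a large $\eta_0$. All of them depend only on $\eps$. From now on, $\eta\ge\eta_0$. The scales are
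\[
T_0=\eta^{1.3},\qquad T_{j+1}=T_j^R,\qquad M_j=T_j^{1/A}.
\]
In particular, $M_0\le\eta^{0.001}$. Powers which denote times are rounded to integers without comment.

\subsection{The cost of a jump}
Define the \emph{excess} of a step by
\[
e_{n+1}=\big(\Lambda_n(x_{n+1}+i)+\beta\log\br{\xi_{n+1}}-L_n\big)^+,
\]
so that
\begin{equation}\label{step}
L_{n+1}+G_{n+1}+\beta\log\br{\xi_{n+1}}\le L_n+e_{n+1}.
\end{equation}

\begin{lemma}\label{lem:excess}
With or without truncation, $\PP(e_{n+1}>s\mid\FF_n)\le8\eta e^{-\eta s}$ for $s\ge0$. In particular, $\EE[e^{Ke_{n+1}}\mid\FF_n]\le2$.
\end{lemma}

\begin{proof}
By \eqref{koebe}, the integral of \eqref{rule} over $[x_n-1,x_n+1]$ is at least $e^{-\eta L_n}/(2\eta)$. Where the excess is greater than $s$, the weight \eqref{rule} is at most $e^{-\eta(L_n+s)}\br{x-x_n}^{-\beta\eta}$. The last factor has integral at most $4$.
\end{proof}

\subsection{The induction}
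For the $M_j$-process, define
\begin{align*}
\XX(n)&=\sqrt{\eta/n}\,\sup\|\osc(0,n)\|_q,&v(n)&=(\eta/n)\,\EE(x_n-x_0)^2,\\
\Loss(n)&=\sup\EE\,e^{K(L_n-L_0)},&\Rec(n)&=\sup\EE\,e^{K(L_n-\Lambda_0(x_0+i\sqrt n))}.
\end{align*}
The suprema are over all pasts. The quantity $v(n)$ depends on the past, and statements about it are meant for every past. Informally, $\Loss$ measures the weakening of the tip, and $\Rec$ measures its failure to recover the strength of a straight slit. By \eqref{koebe}, $\Loss\le\Rec$.

\begin{definition}
Let $p_*\le1/2$ be the absolute constant obtained in Section~\ref{sec:base}. With $T=T_j$, we call level $j$ prepared if the $M_j$-process has the following properties.
\begin{enumerate}
\item[(A)] $\XX(n)\le C_2$ for $T\le n\le T^{1.3}$. If $j\ge1$, this also holds for $T^{\delta_0}\le n\le T$.
\item[(B)] $v(T^{1.3})\le1/2$.
\item[(C)] The processes from any two pasts can be coupled so that their increments at times in $(T,2T]$ agree with probability at least $p_*$.
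\item[(D)] $\Loss(n)\le T$ for $n\le T$, and $\Rec(n)\le T$ for $T\le n\le2T$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:base}
Level $0$ is prepared, and $v(T_0^{1.3})=\zeta(3/2)^{-2}+o(1)$ as $\eta\to\infty$, uniformly in the past.
\end{proposition}

The second proposition extends these finite-time estimates to all times.

\begin{proposition}\label{prop:renew}
If level $j$ is prepared, then the $M_j$-process has the following properties, with $T=T_j$.
\begin{enumerate}
\item[(i)] $\XX(n)\le C_1$ for all $n>T^{1.3}$.
\item[(ii)] There is a number $\sigma_j$ such that $|v(n)-\sigma_j|\le n^{-\alpha}$ for all $n\ge T^{1.25}$.
\item[(iii)] The processes from any two pasts can be coupled so that all their increments after time $T^{1.2}$ agree with probability at least $0.9$.
\item[(iv)] $\Rec(n)\le\sqrt{nT}$ for all $n\ge T$.
\end{enumerate}
\end{proposition}

The third proposition raises the truncation.

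\begin{proposition}\label{prop:next}
If level $j$ is prepared and $\sigma_j\le1/3$, then level $j+1$ is prepared and $|\sigma_{j+1}-\sigma_j|\le T_{j+1}^{-\alpha}$.
\end{proposition}

Since $\zeta(3/2)^{-2}<1/4$ and $\sum_jT_j^{-\alpha}\to0$ as $\eta\to\infty$, these propositions imply that every level is prepared, and that
\begin{equation}\label{sigma}
\sigma:=\lim_{j\to\infty}\sigma_j=\zeta(3/2)^{-2}+o(1)\qquad\text{as }\eta\to\infty.
\end{equation}

\subsection{A coupling lemma}
We record a standard fact. Write $\mathsf H^2(p,\tilde p)=\int(\sqrt p-\sqrt{\tilde p})^2$.

\begin{lemma}\label{lem:hell}
Let $P$ and $\tilde P$ be laws of sequences of length $m$, and let $\tau$ be a stopping time. Suppose that, at times before $\tau$, the two conditional laws of the next term satisfy $\mathsf H^2\le s$. Then $\|P-\tilde P\|_{\mathrm{TV}}\le\sqrt{ms}+P(\tau<m)$.
\end{lemma}

\begin{proof}
The laws of the stopped sequences have Hellinger affinity at least $1-ms/2$, and so they are within $\sqrt{ms}$ in total variation. Couple them maximally. If they agree and $\tau\ge m$, then the full sequences agree.
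\end{proof}

\section{Gaussian behavior at the first scale}\label{sec:base}

This section proves Proposition~\ref{prop:base}. We consider the $M_0$-process from an arbitrary past, and write $T=T_0$ and $\Theta=\eta^{-0.49}$. We first describe the kernel at a straight time.

\begin{lemma}\label{lem:kernel}
There are absolute constants $C_0$ and $c_0$ with the following property. Suppose that $n$ is $(\theta,m)$-straight, with $\theta\ge\max\{\Theta,m^{-0.99}\}$ and $\theta^2\log(m+1)\le c_0$. Let $\mu=\sum_{j=1}^{m-1}b_j\xi_{n+1-j}$ and $I=[-C_0\theta,C_0\theta]$.
\begin{enumerate}
\item[(a)] On $I$, the kernel has density proportional to $e^{-\eta U}$, where $|U'(u)-u-\mu|\le\mathsf{err}$. Here $\mathsf{err}\le C(\theta^3+m^{-0.99})$ and $|\mu|+\mathsf{err}+3\theta\le C_0\theta$.
\item[(b)] The kernel conditioned on $[-2,2]$ gives mass at most $e^{-2\eta\Theta^2}$ to $I^c$.
\item[(c)] If $\eta^{0.01}\le m\le\eta^2$ and $\theta\le\eta^{-0.003}$, then the kernel gives mass at most $e^{-\sqrt\eta}$ to $[-2,2]^c$.
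\end{enumerate}
\end{lemma}

\begin{proof}
Let $U(u)=\Lambda_n(x_n+u+i)-L_n$. Summation by parts gives $|\mu|\le C\theta$. Part (a) follows from \eqref{lin}, applied with $C_0\theta$ in place of $\theta$, if we choose first $C_0$ large and then $c_0$ small.

Applying \eqref{lin} with $\max\{\theta,|u|\}$ gives $U(u)=u^2/2+O(\theta|u|+u^4)$ for $|u|\le\theta_*$. Thus $U(u)\ge u^2/4$ for $C_0\theta\le|u|\le u_0$, where $u_0$ is an absolute constant. For $|u|\ge u_0$, the term $a_0$ in \eqref{action} at the point $x_n+u+i$ is at least $c/u^2$. Lemmas~\ref{lem:lin} and~\ref{lem:remote} then give
\[
U(u)\ge c/u^2-C\theta^2\log(m+1)-Cm^{-0.99}(1+|u|)^7.
\]
For $u_0\le|u|\le2$, this is bounded below by a positive constant. Under the hypotheses of (c), it is at least $c\eta^{-0.002}$ for $2\le|u|\le M_0$. Since $\int_{-1}^1e^{-\eta U}\ge1/(2\eta)$, parts (b) and (c) follow.
\end{proof}

To invert \eqref{ar}, define $c_j$ by $\sum_jc_jz^j=1/\sum_jb_jz^j$. Kaluza's theorem \cite{Kal} states that $c_j\le0$ for $j\ge1$ whenever $(b_j)$ is positive and log-convex with $b_0=1$. As $b_n=\sum_{j=1}^n|c_j|b_{n-j}$, it follows that
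\begin{equation}\label{kaluza}
|c_j|\le b_j,\qquad\sum_{j\ge0}c_j=\zeta(3/2)^{-1},\qquad\sum_{j\ge0}|c_j|\le2.
\end{equation}

We realize the process using independent $N(0,1/\eta)$ variables $\omega_n$. At each step, separate randomness decides whether $|\xi_n|>2$, and if so determines $\xi_n$. Otherwise, $\xi_n$ is the image of $\omega_n$ under the increasing map which carries $N(0,1/\eta)$ to the kernel conditioned on $[-2,2]$. Set
\[
\chi^s_k=\sum_{j<k}c_j\,\omega_{s+k-j}.
\]

\begin{lemma}\label{lem:straighten}
There is an event $\GG$, with $\PP(\GG^c)\le\exp(-\eta^{0.01})$, on which there is a time $s\le\eta^{0.02}$ such that
\begin{equation}\label{approx}
\xi_{s+k}=\chi^s_k+O(k^{-0.9}+\eta^{-1.4})\qquad\text{for }1\le k\le\eta^{1.7}-s.
\end{equation}
\end{lemma}

\begin{proof}
Let $\GG$ be the event that, up to time $\eta^{1.7}$:
\begin{itemize}
\item every excess is at most $\eta^{-0.9}$;
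\item for every $s$ and $j$, every sum of $j$ consecutive terms of $\chi^s$ is at most $\Theta\sqrt j$ in size, and in particular $|\omega_n|\le\Theta$;
\item no increment exceeds $2$ in size at a step where this has conditional probability at most $e^{-\sqrt\eta}$.
\end{itemize}
The sums in the second item are Gaussian, with variance at most $4j/\eta$ by \eqref{kaluza}. With Lemma~\ref{lem:excess}, this gives the bound on $\PP(\GG^c)$. The rest of the argument is deterministic, on $\GG$.

\textbf{Step 1: Choice of $s$.} Let $k_0$ be a large absolute constant, and let $g>0$ be small in terms of $k_0$. Lemma~\ref{lem:amb}(a) gives $L_n\ge L_0-C\log\eta$ for $n\le\eta^{0.02}$. Summing \eqref{step}, we see that there are $O_{g,\beta}(\log\eta)$ times $n\le\eta^{0.02}$ at which $G_n>g$ or $|\xi_n|>2$. Choose $s\ge1$ so that $[s,s+\eta^{0.01}]\subset[1,\eta^{0.02}]$ contains none of them. Define
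\[
\rho_k=\sum_{j<k}b_j\xi_{s+k-j}-\omega_{s+k}.
\]
We claim that
\begin{equation}\label{resid}
|\rho_k|\le k^{-0.9}+\eta^{-1.4}.
\end{equation}
Since $\xi_{s+k}=\chi^s_k+\sum_{j<k}c_j\rho_{k-j}$, the bound \eqref{resid} up to a given index implies \eqref{approx} up to that index, with a constant which does not depend on $k_0$.

For $k\le k_0$, Lemma~\ref{lem:rigid} and the bound on the excess give $\frac12\log(1+\xi_{s+k}^2)\le\delta+\eta^{-0.9}$, where $\delta\to0$ as $g\to0$. So \eqref{resid} holds for $k\le k_0$.

\textbf{Step 2: Induction on $k$.} Let $k>k_0$ and $n=s+k-1$. By \eqref{approx} for smaller indices, $n$ is $(\theta,k)$-straight with $\theta=C(\Theta+k^{-0.4})$. Lemma~\ref{lem:kernel} therefore applies. We have $|\xi_{n+1}|\le2$, by the choice of $s$ if $k\le\eta^{0.01}$, and by part (c) of the lemma otherwise.

By part (a) and monotonicity of likelihood ratios, the kernel conditioned on $I$ lies stochastically between the two laws $N(-\mu\pm\mathsf{err},1/\eta)$ conditioned on $I$. By parts (a) and (b), conditioning on $I$ changes the distribution functions of these Gaussian laws, and of the kernel conditioned on $[-2,2]$, by at most $e^{-2\eta\Theta^2}$. On the other hand, every interval of length $\eta^{-2}$ which meets $[-\Theta,\Theta]$ has $N(0,1/\eta)$ measure at least $e^{-\eta\Theta^2}$. Hence
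\[
|\rho_k|=|\xi_{n+1}+\mu-\omega_{n+1}|\le\mathsf{err}+\eta^{-2}\le C(\eta^{-1.47}+k^{-0.99}).
\]
This implies \eqref{resid} when $k_0$ and $\eta$ are large.
\end{proof}

Summing \eqref{approx} shows that, on $\GG$,
\begin{equation}\label{calm}
|x_n-x_{n-j}|\le2\Theta\sqrt j\qquad\text{for }T\le n\le2T\text{ and }j\le n-T/2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
The random variables in (A), (B), and (D) are bounded by fixed powers of $\eta$, by Lemma~\ref{lem:amb}(a). The event $\GG^c$ therefore contributes negligibly to their moments.

\emph{Properties (A) and (B).} Let $S_l=\sum_{k\le l}\chi^0_k$, and let $\eta^{1.3}\le n\le\eta^{1.69}$. On $\GG$,
\[
\max_{l\le n}|x_l-x_0-S_l|\le C(\eta^{0.021}+n^{0.1}+n\eta^{-1.4})\le\eta^{-0.01}\sqrt{n/\eta}.
\]
The sequence $S$ is the convolution of $(c_j)$ with a Gaussian random walk. By \eqref{kaluza} and Doob's inequality, $\|\max_{l\le n}|S_l|\|_q\le C(q)\sqrt{n/\eta}$, and $\operatorname{Var}S_n=(\zeta(3/2)^{-2}+o(1))\,n/\eta$. This proves (A), (B), and the asymptotics of $v$.

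\emph{Property (D).} We work on $\GG$. If $n\le\eta^{0.8}$, then \eqref{step} gives $L_n\le L_0+1$. If $\eta^{0.8}\le n\le2T$, then \eqref{approx} gives $|x_n-x_{n-j}|\le\eta^{-0.3}\sqrt j$ for all $j\le n$. By Lemma~\ref{lem:lin} and \eqref{parts}, the backward flow from $x_n+i$ has $\sum_{j<n}a_j\le1$ and ends within bounded hyperbolic distance of $x_0+i\sqrt n$. So $L_n\le\Lambda_0(x_0+i\sqrt n)+C\le L_0+C$. As $e^{CK}+1\le T$, (D) follows.

\emph{Property (C).} Let $T\le n<2T$, and suppose that the bound \eqref{calm} holds at time $n$. Lemma~\ref{lem:kernel} applies with $\theta=2\Theta$, $\mu=\sum_{T/2<l\le n}b_{n+1-l}\xi_l$, and $\mathsf{err}\le C\eta^{-1.28}$. On $I$, the logarithm of the density ratio of the kernel to $N(-\mu,1/\eta)$ oscillates by at most $C\eta\Theta\,\mathsf{err}\le C\eta^{-0.77}$. Both laws give superpolynomially small mass to $I^c$. They therefore satisfy $\mathsf H^2\le C\eta^{-1.54}$.

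By Lemma~\ref{lem:hell}, with probability $1-o(1)$, the conditional law of $(\xi_{T+1},\dots,\xi_{2T})$ given $\FF_T$ is within $o(1)$ in total variation of the Gaussian law defined by
\[
\sum_{T<l\le T+k}b_{T+k-l}\,\xi_l=\omega_{T+k}-\varphi_k,\qquad\text{where}\quad\varphi_k=\sum_{T/2<l\le T}b_{T+k-l}\,\xi_l,\quad1\le k\le T.
\]
On $\GG$, we have $\xi_l=\chi^0_l+O(\eta^{-1.17})$ for $T/2<l\le T$. So $\varphi_k$ differs by $O(\eta^{-1.17}k^{-1/2})$ from a centered Gaussian variable of variance at most $4\eta^{-1}\sum_{j\ge k}b_j^2\le C/(\eta k^2)$. Hence $\eta\sum_k\varphi_k^2\le C$ with probability at least $3/4$.

Two of these Gaussian laws, with parameters $\varphi$ and $\tilde\varphi$, have Hellinger affinity $\exp(-\eta|\varphi-\tilde\varphi|^2/8)$. To obtain (C) with an absolute constant $p_*$, run the two processes independently for $T$ steps, and then couple the next $T$ increments maximally.
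\end{proof}

\section{Renewal and diffusivity}\label{sec:renew}

We now prove Proposition~\ref{prop:renew}. Coupling in blocks under a square-summability condition is a technique from the theory of chains with infinite memory \cite{JO,JOP}. Here the decay of memory holds only with high probability, and we must establish it along the way.

\begin{proof}[Proof of Proposition~\ref{prop:renew}]
Write $M=M_j$. Assume inductively that $\XX\le C_2$ on $[T,N]$, for some $N\ge T^{1.3}$. We will show that $\XX(N+1)\le C_1$. Call $m\in[T,N]$ \emph{small} if $j=0$ and $m\le T^{1/\delta_0}$.

\textbf{Step 1: Decay of memory.} Let $m\in[T,N]$ and $n\ge m$. We claim that, except with probability $2m^{-4}$,
\begin{equation}\label{good}
r_m(x_n+i)\le m^{-0.97},\quad\text{and $n$ is $(2\Theta,T/2)$-straight if $m$ is small}.
\end{equation}
The second assertion is \eqref{calm}, for the process restarted at time $n-T$.

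For the first, let $4^k\le m<4^{k+1}$. Let $l_0$ be the least integer with $4^{l_0}\ge T$ if $j=0$, and with $4^{l_0}\ge T^{\delta_0}$ if $j\ge1$. Consider the time intervals $[n-4^{l_0+1},n]$ and $[n-4^{l+1},n-4^l]$ for $l_0<l<k$. For $l_0\le l<k$, let $2^lO_l$ be the oscillation on the corresponding interval. Given the history at the start of that interval, $\|O_l\|_q\le2C_2\eta^{-1/2}$.

If $l\ge l_0$ is bad, then $O_{l'}>\frac14\theta_*(3/2)^{l-l'}$ for some $l'\in[l_0,l]$. The number $B'$ of bad $l\in[l_0,k)$ is thus at most $\sum_lN_l$, where $N_l$ counts the integers $d\ge0$ with $O_l>\frac14\theta_*(3/2)^d$. For $q$ and $\eta$ large, Markov's inequality bounds the conditional expectation of $e^{5N_l/\delta_0}$ by $2$. Therefore
\[
\PP(B'\ge\delta_0\log m)\le2^km^{-5}\le m^{-4}.
\]
If $m$ is not small, then $l_0\le\delta_0\log m+1$. If $m$ is small, then straightness leaves only boundedly many bad $l<l_0$. In both cases, Lemma~\ref{lem:contract} and the choice of $\delta_0$ give $r_m\le Cm^{-0.98}$, which proves the claim.

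\textbf{Step 2: Comparison of kernels.} Suppose that two histories share their last $m$ increments, and that \eqref{good} holds. Note that \eqref{good} depends only on these increments. By \eqref{action} and Lemma~\ref{lem:remote}, the two kernels satisfy $\tilde p\propto pe^{V}$, where
\[
|V(u)|\le\lambda|u|,\qquad\lambda=8\eta\,m^{-0.97}(1+M)^6.
\]
Since $\lambda M\le1$, we have $\mathsf H^2(p,\tilde p)\le C\lambda^2\int u^2p$. If $m$ is not small, then $\eta\le m^{0.01}$ and $M\le m^{0.001}$. If $m$ is small, then $\int u^2p\le C\Theta^2$ by Lemma~\ref{lem:kernel}, so the bound is at most $C\eta^{1.032}m^{-1.94}$, where $\eta\le m^{1/1.3}$. In both cases,
\begin{equation}\label{hm}
\mathsf H^2(p,\tilde p)\le m^{-1.1}.
\end{equation}

\textbf{Step 3: The coupling.} An \emph{attempt} begins with the coupling of property (C). It continues through blocks of lengths $m=T,2T,4T,\dots$, as long as $m\le N$, and couples the increments in each block maximally, given the histories. The attempt fails if the increments disagree in $(T,2T]$ or in one of these blocks. A new attempt then starts at the end of that block. A successful attempt lasts more than $N$ steps.

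If an attempt reaches the block of length $m$, then the last $m$ increments agree. By Step 1, \eqref{hm}, and Lemma~\ref{lem:hell}, the probability that an attempt fails in this block is at most $2m^{-0.05}$. So each attempt succeeds with conditional probability at least $p_*/2$.

Let $b\in[T^{1.2},N]$. An attempt fails after more than $b^{0.9}$ steps with probability at most $Cb^{-0.045}$. Considering the first $(\log b)^2$ attempts, we conclude that
\begin{equation}\label{coupled}
\text{the increments agree on $(b^{0.91},N]$, except with probability $b^{-0.04}$.}
\end{equation}
By H\"older's inequality and $q\ge8$, the two displacements at time $b$ differ by at most $b^{-0.014}\sqrt{b/\eta}$ in $L^2$. We apply this first to a past and its reflection, and then to two arbitrary pasts. Writing $\tilde v$ for the value of $v$ at the second past, we obtain
\begin{equation}\label{drift}
|\EE(x_b-x_0)|\le b^{-0.014}\sqrt{b/\eta},\qquad|v(b)-\tilde v(b)|\le b^{-0.013}.
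\end{equation}

\textbf{Step 4: Martingale approximation.} Let $b\in[T^{1.2},N]$ and $n\in[b^{1.005},b^{1.02}]$. Divide $[0,n]$ into $k=\lfloor n/b\rfloor$ blocks of length $b$ and a remainder. Subtracting conditional means from the displacements over the blocks gives martingale differences $D_1,\dots,D_k$. By \eqref{drift}, the absolute values of the conditional means sum to at most $b^{-0.004}\sqrt{n/\eta}$. The largest oscillation within a block or the remainder has $L^q$ norm at most
\[
(k+1)^{1/q}C_2\sqrt{b/\eta}\le b^{-0.0015}\sqrt{n/\eta}.
\]
Orthogonality of the $D_l$ and \eqref{drift} now give $|v(n)-\tilde v(b)|\le b^{-0.001}$.

If $T^{1.25}\le n\le n'\le\min\{n^{1.01},N\}$, then $b=\lfloor n^{1/1.005}\rfloor$ can be used for both $n$ and $n'$. Chaining the resulting estimates along $n,n^{1.01},n^{1.01^2},\dots$ yields
\begin{equation}\label{cauchy}
|v(n)-\tilde v(n')|\le n^{-\alpha}\qquad\text{for }T^{1.25}\le n\le n'\le N.
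\end{equation}
By (B), it follows that $v\le1$ on $[T^{1.25},N]$.

Now take $n=N+1$ and $b=\lfloor n^{1/1.005}\rfloor$. The conditional variances of the $D_l$ sum to at most $n/\eta$. The martingale Rosenthal inequality \cite[Chapter~2]{HH} gives
\[
\Big\|\max_{k'\le k}\Big|\sum_{l\le k'}D_l\Big|\Big\|_q\le C(q)\Big(\sqrt{n/\eta}+\Big(\sum_l\EE|D_l|^q\Big)^{1/q}\Big)\le2C(q)\sqrt{n/\eta}.
\]
Thus $\XX(N+1)\le C_1$, for a constant $C_1$ which depends only on $q$. This completes the induction and proves (i). Steps 1--4 now apply with $N=\infty$, so (ii) follows from \eqref{cauchy}, and (iii) follows from \eqref{coupled}.

\textbf{Step 5: Recovery.} Let $C$ be the constant of Lemma~\ref{lem:amb}(b). If $q\ge CK$ and $\eta$ is large, then
\begin{equation}\label{double}
\EE\big(1+\osc(0,k)/\sqrt k\big)^{CK}\le1.1\qquad\text{for all }k\ge T.
\end{equation}
For $n>2T$, condition on the first $\lfloor n/2\rfloor$ steps. Lemma~\ref{lem:amb}(b) and \eqref{double} give $\Rec(n)\le1.1\,\Rec(\lceil n/2\rceil)$. Starting from (D), we obtain (iv) by induction.
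\end{proof}

\section{Collapse onto a single tip}\label{sec:jumps}

Suppose that level $j$ is prepared, and write $T=T_j$, $M=M_j$, $T'=T_{j+1}$, and $M'=M_{j+1}$. Note that $M'\le T^{1/4}$ and $\eta\le T^{0.77}$. We treat two processes at once:
\begin{enumerate}
\item[(I)] the $M'$-process from an arbitrary past;
\item[(II)] the process of Definition~\ref{def}, with $j$ large in terms of $C_F$.
\end{enumerate}
A \emph{long jump} is an increment of size greater than $M$. Let $J_n$ be the number of long jumps up to time $n$. Let $t_k$ be the time of the $k$th one, with $t_0=0$. We call the periods between long jumps \emph{runs}. During a run, the process can be coupled to agree with an $M$-process.

By Lemma~\ref{lem:amb}, part (a) in case (I) and part (c) in case (II), there is $D\ge11H$, depending only on $H$ and $K$, such that
\begin{equation}\label{crude}
e^{K|L_n-L_0|}\le T^D\quad\text{and}\quad e^{K|L_n-\Lambda_0(x_0+i\sqrt n)|}\le T^D\qquad\text{for }1\le n\le T^H.
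\end{equation}
We set $k_1=\lceil D+q\rceil$ and fix $C_2=k_1C_1+2$. These numbers do not depend on $j$ or $\eta$.

\begin{lemma}\label{lem:few}
For $n\le T^H$ and $k\ge1$,
\begin{equation}\label{credit}
\EE\big[e^{K(L_n-L_0)};\,J_n\ge k\big]\le T^{-6Hk}.
\end{equation}
The same bound holds for the process restarted at a stopping time. Moreover, $\PP(J_n\ge k_1)\le T^{-2D-6Hq}$. In case (I), $\|\osc(0,n)\|_q\le C_2\sqrt{n/\eta}$ for $T^{1.5}\le n\le T^H$.
\end{lemma}

\begin{proof}
Fix the number $l$ of long jumps and their times, and condition successively. By (D) and Proposition~\ref{prop:renew}(iv), each of the $l+1$ runs contributes a factor of at most $T^H$. By \eqref{step} and Lemma~\ref{lem:excess}, each long jump contributes at most $2M^{-K\beta}=2T^{-12H}$. There are at most $T^{Hl}$ choices of times. The left-hand side of \eqref{credit} is therefore at most $\sum_{l\ge k}(2T^{-9H})^l\le T^{-6Hk}$. This argument does not use the initial condition. The bound on $\PP(J_n\ge k_1)$ follows from \eqref{credit} and \eqref{crude}.

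In case (I), we add the oscillations of the first $k_1$ runs, the sizes of $k_1$ jumps, and the contribution of $\{J_n\ge k_1\}$. By Proposition~\ref{prop:renew}(i),
\[
\|\osc(0,n)\|_q\le k_1C_1\sqrt{n/\eta}+k_1M'+nM'T^{-6H}\le C_2\sqrt{n/\eta}.\qedhere
\]
\end{proof}

Since there are few long jumps, some run is long. The next lemma shows that the tip recovers during this run, and that long jumps then stop.

\begin{lemma}\label{lem:clean}
For $T^{1.5}\le n\le T^H$,
\[
\EE\,e^{K(L_n-\Lambda_0(x_0+i\sqrt n))}\le T^{0.1}\sqrt{nT}\qquad\text{and}\qquad\PP(|\xi_{n+1}|>M)\le T^{-10H}.
\]
\end{lemma}

\begin{proof}
Let $\lambda=\Lambda_0(x_0+i\sqrt n)$ and $l=\lfloor n/(2k_1)\rfloor\ge T$. Let $E$ be the event that $J_n<k_1$ and, in case (I), also $\osc(0,n)\le T^{c/K}\sqrt n$, for a small absolute constant $c$. By Lemma~\ref{lem:few}, $\PP(E^c)\le2T^{-2D}$, provided that $q\ge2DK/c$. On $E$, Lemma~\ref{lem:amb}(a) or (c) gives
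\begin{equation}\label{level}
\big|\Lambda_t(x+i\sqrt m)-\lambda\big|\le\frac{\log T}{20K}\qquad\text{for }t\le n\text{ and }l\le m\le n.
\end{equation}
Here $|x-x_t|\le M'$ in case (I), and $x$ is arbitrary in case (II).

On $E$, there is $k<k_1$ such that $t_k+l\le n$ and $(t_k,t_k+l]$ contains no long jump. Fix $k$ and distinguish two possibilities.

If $(t_k,n]$ contains no long jump, we use \eqref{level} to replace $\lambda$ by $\Lambda_{t_k}(x_{t_k}+i\sqrt{n-t_k})$, and then condition on $\FF_{t_k}$. By Proposition~\ref{prop:renew}(iv), the contribution to $\EE e^{K(L_n-\lambda)}$ is at most $T^{0.05}\sqrt{nT}$.

Otherwise, we replace $\lambda$ by $\Lambda_{t_k}(x_{t_k}+i\sqrt l)$. We apply \eqref{credit} after time $t_k+l$, and Proposition~\ref{prop:renew}(iv) on $(t_k,t_k+l]$. The contribution is at most $T^{0.05}\sqrt{nT}\,T^{-6H}$.

By \eqref{crude}, the event $E^c$ contributes at most $1$. Summing over $k$ proves the first bound.

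For the second, \eqref{koebe} and \eqref{level} show that $\Lambda_n(x_{n+1}+i)\ge\lambda-(\log T)/(20K)$ on $E$. On this event, a long jump at time $n+1$ forces
\[
\beta\log M\le L_n-\lambda+e_{n+1}+\frac{\log T}{20K}.
\]
By Markov's inequality, $\PP(|\xi_{n+1}|>M)\le\PP(E^c)+2T^{0.15}\sqrt{nT}\,T^{-12H}\le T^{-10H}$.
\end{proof}

A union bound gives the following consequence, in both cases.
\begin{equation}\label{switch}
\begin{minipage}{0.85\textwidth}
Except with probability $T^{-9H}$, the process agrees until time $T^H$ with one that evolves as an $M$-process from time $T^{1.5}$ onward.
\end{minipage}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:next}]
We work in case (I). We have $T^{1.5}\le(T')^{\delta_0}$ and $(T')^{1.3}\le T^H$, so property (A) is contained in Lemma~\ref{lem:few}. The bound on $\Rec$ in (D) follows from Lemma~\ref{lem:clean}. By \eqref{credit}, for $n\le T'$, raising the truncation increases $\Loss(n)$ by at most $1$. So $\Loss(n)\le\sqrt{T'T}+1\le T'$, which completes (D).

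By \eqref{switch} and Proposition~\ref{prop:renew}(iii), the laws of the increments on $(T',2T']$ from any two pasts are within $0.1+2T^{-9H}$ in total variation. This gives (C).

Lastly, let $n=(T')^{1.3}$. By \eqref{switch}, $x_n-x_0$ is within $T^2$, in $L^2$, of the displacement of an $M$-process over $n-T^{1.5}$ steps. Proposition~\ref{prop:renew}(ii) then gives $|v(n)-\sigma_j|\le2n^{-\alpha}$ for the $M'$-process. This proves (B), so level $j+1$ is prepared. Applying (ii) at that level, we find $|\sigma_{j+1}-\sigma_j|\le3n^{-\alpha}\le T_{j+1}^{-\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:collapse}]
Choose $j$ with $T_j^{1.5}\le n<T_{j+1}^{1.5}$. Then $M_j\le n^{1/1000}$ and $n\le T_j^H$. The theorem follows from Lemma~\ref{lem:clean} in case (II).
\end{proof}

\section{Convergence to SLE}\label{sec:limit}

We prove Theorem~\ref{thm:sle} with $\kappa=4\sigma/\eta$. By \eqref{sigma}, this also proves Theorem~\ref{thm:kappa}, and $\kappa\in(0,4)$ when $\eta_0$ is large.

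We use two published results. First, for $\kappa\le4$, the curve $\gamma$ is almost surely simple, $\gamma(0,\infty)\subset\HH$, and $g_t^{-1}(\sqrt\kappa B_t+iy)\to\gamma(t)$ as $y\downarrow0$, uniformly in $t\le1$ \cite{RS}. Second, suppose that $f$ is univalent on $\HH$, and that an interval has harmonic measure at least $c$ from $w$. Then some hyperbolic geodesic from $w$ to the interval has an image of length at most $C(c)\,|f'(w)|\im w$ \cite[Corollary~4.18]{Pom}.

\begin{proof}[Proof of Theorem~\ref{thm:sle}]
Let $N=\lceil4/h^2\rceil$, and choose $j$ so that $T=T_j$ satisfies $T^{H/R}\le N<T^H$. Then $j\to\infty$ as $h\to0$. By \eqref{switch}, we may assume that the process is an $M_j$-process after time $T^{1.5}$.

\textbf{Step 1: The attachment points.} For $n\le T^{1.5}$, Lemma~\ref{lem:amb}(c) gives $|\Lambda_n(x+i)|\le\log T$ for every $x$. By Lemma~\ref{lem:excess}, with probability tending to one, the first $T^{1.5}$ increments are at most $T^{3/\beta}$ in size. Their total size is then at most $T^{4/\beta}\le N^{1/5}$.

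Divide the remaining time into blocks of length $b=\lfloor N^{0.99}\rfloor$. As in Step 4 of Section~\ref{sec:renew}, the sum of the conditional means and the oscillations within blocks are negligible on the scale $\sqrt N$. By Proposition~\ref{prop:renew}, the martingale differences have conditional variances $(\sigma+o(1))b/\eta$, uniformly, and $L^q$ norms $O(\sqrt b)$. The martingale invariance principle \cite[Chapter~4]{HH} shows that $hx_{n(t)}$ converges in distribution to $\sqrt\kappa B_t$.

Each slit corresponds to constant driving for Loewner time $1/4$. Thus $w\mapsto h\Phi_n(w/h)$ is the inverse Loewner map, at time $nh^2/4$, for the driving function $hx_{n(t)}$. By Gr\"onwall's inequality for the reverse Loewner equation, for each fixed $y>0$,
\begin{equation}\label{above}
h\Phi_{n(t)}(x_{n(t)}+iy/h)\longrightarrow g_t^{-1}(\sqrt\kappa B_t+iy),
\end{equation}
uniformly in $t$ and jointly with the driving function.

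\textbf{Step 2: The tips.} Fix $\delta>0$, and let $y$ be small in terms of $\delta$. In this step, $C$ may depend on $\delta$ and $F$, but not on $y$ or $N$. Let $s$ be a power of two in $[N^{0.05}/2,\,y\sqrt N]$, so that $s^2\ge T$. Let $n\in[\delta N/2,N]$ be a multiple of $s^2$.

Going backward from time $n$, apply Lemma~\ref{lem:amb}(b) on blocks of lengths $s^2,2s^2,4s^2,\dots$, until the squared height lies in $[\delta N/8,\delta N/4]$. Then apply Lemma~\ref{lem:amb}(c). By \eqref{double}, we obtain
\[
\Lambda_n(x_n+is)\le-\tfrac12\log N+C+W,\qquad\text{where }\EE e^{KW}\le N/s^2.
\]
So $|\Phi_n'(x_n+is)|\le C$, except with probability $(s/\sqrt N)^{K-2}$. Also, $\osc(n,n+s^2)\le s(\sqrt N/s)^c$, except with probability $(s/\sqrt N)^{cq}$. If the absolute constant $c$ is small enough, then Lemma~\ref{lem:amb}(a) extends the derivative bound to the times in $[n,n+s^2]$ and the heights in $[s,2s]$, at the cost of a factor $C(\sqrt N/s)^{1/2}$.

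We sum the exceptional probabilities over $n$ and $s$. Except with probability $Cy$,
\[
|\Phi_n'(x_n+is)|\le CN^{1/4}s^{-1/2}\qquad\text{for all }n\in[\delta N,N]\text{ and }s\in[N^{0.05},y\sqrt N].
\]
On this event, \eqref{koebe} gives $|\Phi_n'(x_n+is)|\le CN^{3/8}s^{-3}$ for $1\le s\le N^{0.05}$. For $s\le1$, the bound $CN^{3/8}$ holds because $\Phi_n(x_n+is)=\Phi_{n-1}(x_n+i\sqrt{1+s^2})$. Integrating in $s$,
\[
h\big|\Phi_n(x_n)-\Phi_n(x_n+iy\sqrt N)\big|\le C\sqrt y+o(1)\qquad\text{for }n\in[\delta N,N].
\]
For $n\le\delta N$, the hull $\mathcal H_n$ lies within distance $\sqrt n+\max_{k\le n}|x_k|$ of the origin. We combine these bounds with \eqref{above}, and let $h$, $y$, and $\delta$ tend to zero in turn. This shows that $h\Phi_{n(t)}(x_{n(t)})$ converges uniformly to $\gamma(t)$, jointly with the driving function.

\textbf{Step 3: The cluster.} The tips belong to the hull, so it remains to show that no part of the hull is far from $\gamma$. Let $n\ge\delta N$. By Step 2 and \eqref{koebe}, $|\Phi_{n-1}'(x_n+2i)|\le CN^{3/8}$. Hence there are geodesics from $x_n+2i$ to $[x_n-2,x_n-1]$ and to $[x_n+1,x_n+2]$ whose images under $\Phi_{n-1}$ have length $o(\sqrt N)$. These images form a crosscut $\Gamma_n$ of $\HH\setminus\mathcal H_{n-1}$. It separates the $n$th particle from infinity, and lies within $o(\sqrt N)$ of the tip of that particle.

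Consider a path in $\HH$ from infinity to $\mathcal H_n$, and let $k$ be the index of the first particle it meets. Either $k<\delta N$, or the path crosses $\Gamma_k$. Fix $r'>0$, and realize the convergence of Step 2 on one probability space. With probability tending to one as $h$ and then $\delta$ tend to zero, every path from infinity to $h\mathcal H_{n(t)}$ therefore passes within $r'$ of $\gamma[0,t]$, for all $t\le1$.

On the other hand, $\gamma$ is simple and meets $\R$ only at the origin. By compactness, for each $r>0$ there is almost surely $r'>0$ with the following property. For all $t\le1$, every point of $\HH$ at distance at least $r$ from $\gamma[0,t]$ can be joined to infinity by a path which stays farther than $r'$ from $\gamma[0,t]$. Such points are outside $h\mathcal H_{n(t)}$. This proves the Hausdorff convergence. The theorem follows on applying the Lipschitz map $F$.
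\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}

\subsection{Linearization at a straight tip}

\begin{proof}[Proof of Lemma~\ref{lem:lin}]
By \eqref{parts}, $|X_j|\le4\theta\sqrt{j+1}$ for $j<m$. Induction in \eqref{flow} gives $y_j\ge(j+1)/2$, and then
\[
y_{j+1}-y_j=1+O(\theta^2),\qquad Y_{j+1}-Y_j=\big(\sqrt{j+2}-\sqrt{j+1}\big)\big(1+O(\theta^2)\big).
\]
Substituting into \eqref{parts}, we find that $Q_j=O(\theta(j+1))$ and
\[
Q_j=\widehat Q_j+O\big(\theta^3(j+1)\big),\qquad\text{where }\widehat Q_j=u+\sum_{l=1}^j\sqrt{l+1}\,\xi_{n+1-l}.
\]
By \eqref{abound}, $a_j\le C\theta^2/(j+1)$. Write $w_j'=dw_j/dw$. Then
\[
|w_j'|=Y_j^{-1}\exp\Big(\sum_{l<j}a_l\Big)=(j+1)^{-1/2}\exp\big(O(\theta^2\log(j+2))\big).
\]
For small $\theta_*$, this proves the first three assertions.

Next, we differentiate in $u$. We have $\arg Z_j=\pi/2+O(\theta)$ and
\[
|\arg w_j'|\le\sum_{l<j}\big|\arctan(Q_l/y_l)-\arctan(Q_l/y_{l+1})\big|\le C\theta\log(j+2).
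\]
Therefore
\[
\partial_uQ_j=\im(Z_jw_j')=1+O\big(\theta^2(j+1)^{0.01}\big),\qquad\partial_uy_j=2Y_j\im w_j'=O\big(\theta(j+1)^{0.01}\big).
\]
Differentiating the first identity of \eqref{flow} gives $\partial_u(y_{j+1}-y_j)=O(\theta(j+1)^{-0.99})$. Now write
\[
a_j=\tfrac12\log(1+\pi_jQ_j^2),\qquad\pi_j=\frac{(y_{j+1}-y_j)(y_{j+1}+y_j)}{y_j^2\,(y_{j+1}^2+Q_j^2)},
\]
and let $\hat\pi_j=(j+1)^{-2}-(j+2)^{-2}$. The preceding estimates show that $\pi_j=\hat\pi_j(1+O(\theta^2))$ and $\partial_u\log\pi_j=O(\theta(j+1)^{-0.99})$. Hence
\[
\partial_ua_j=\hat\pi_j\widehat Q_j+O\big(\theta^3(j+1)^{-1.99}\big).
\]
Exchanging the order of summation,
\[
\sum_{j<m}\hat\pi_j\widehat Q_j=u+\sum_{l=1}^{m-1}b_l\xi_{n+1-l}-\frac{\widehat Q_{m-1}}{(m+1)^2},
\]
and the last term is $O(1/m)$. Finally, $|\partial_u\Lambda_{n-m}(w_m)|\le4r_m(w)$ by \eqref{koebe}. Differentiating \eqref{action} proves \eqref{lin}.
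\end{proof}

\subsection{Contraction in the presence of bad scales}

\begin{proof}[Proof of Lemma~\ref{lem:contract}]
Along the backward flow from $x_n+i$, we have $(r_{j+1}/r_j)^2=(Q_j^2+y_j^2)/(Q_j^2+y_{j+1}^2)$. Suppose that $X_j^2\le s$. Then $Q_j^2\le sy_j$, and the identity
\[
(sy_j+y_{j+1}^2)(s+y_j)-y_j(s+y_{j+1})^2=s(y_{j+1}-y_j)^2
\]
shows that
\begin{equation}\label{mono}
r_{j+1}(s+y_{j+1})\le r_j(s+y_j).
\end{equation}
Moreover, by \eqref{flow}, the quantity $y_j+s\log y_j$ increases by at least one at this step.

Let $\nu_l=4^{-l}y_{4^l}$. Then $\nu_0\ge1$, $\nu_l\le2$, and $\nu_{l+1}\ge\nu_l/4$. If $l$ is not bad, then \eqref{parts} allows us to take $s=4\theta_*^24^l$ for the $3\cdot4^l$ steps $j\in[4^l,4^{l+1})$. Over these steps, either $y_j$ increases by at least $4^l$, or $\log y_j$ increases by at least $1/(2\theta_*^2)\ge\log16$. So $\nu_{l+1}\ge\min\{1/4,\,4\nu_l\}$.

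Consequently, the nonnegative integer $\lceil\log_4(1/(4\nu_l))\rceil^+$ starts at zero and increases by at most one at a bad $l$. At any other $l$, it decreases if it is positive, and stays zero otherwise. Call $l$ \emph{regular} if it is not bad and $\nu_l\ge1/4$, in which case also $\nu_{l+1}\ge1/4$. We have shown that at most $2B$ indices are not regular.

For regular $l$, \eqref{mono} gives
\[
\frac{r_{4^{l+1}}}{r_{4^l}}\le\frac{1+16\theta_*^2}{4}\cdot\frac{\nu_l}{\nu_{l+1}}.
\]
For all other $l$, the ratio is at most one. The regular indices form at most $2B+1$ intervals, and on each the factors $\nu_l/\nu_{l+1}$ telescope to at most $8$. The lemma follows once $1+16\theta_*^2\le4^{0.01}$.
\end{proof}

\end{document}
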